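\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newcommand{\IR}{\mathbb R}\newcommand{\IC}{\mathbb C}
\newcommand{\IP}{\mathbb P}\newcommand{\IZ}{\mathbb Z}
\newcommand{\IQ}{\mathbb Q}\newcommand{\GW}{\mathrm{GW}}
\newcommand{\im}{\operatorname{Im}}\newcommand{\re}{\operatorname{Re}}
\newcommand{\ch}{\operatorname{ch}}\newcommand{\del}{\partial}
\newcommand{\cF}{\mathcal F}\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}\newcommand{\ph}{\varphi}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\title[An exact formula for the Tian--Yau metric]{An exact formula for the Tian--Yau metric in terms of Vafa--Witten invariants of $\IP^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

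\begin{document}

\begin{abstract}
The complement of a smooth cubic in $\IP^2$ carries a complete Ricci-flat metric, whose existence is due to Tian and Yau. We give an exact, convergent formula for this metric outside a compact set. Its coefficients are the $\mathrm U(N)$ Vafa--Witten partition functions of $\IP^2$, for all $N$ at once, and the genus zero Gromov--Witten invariants of local $\IP^2$. The gauge coupling is the modulus of the cubic. This proves the Gaiotto--Moore--Neitzke description of the metric at large volume, and it realizes S-duality as an isometry of the fully instanton-corrected geometry.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Vafa and Witten \cite{VW} tested S-duality on generating functions of Euler numbers of instanton moduli spaces. For $\IP^2$ these functions are defined as follows. Let $\gamma=(N,d,\ch_2)$ be a Chern character with $N\ge1$, and set $\Delta:=\frac{d^2}{2N^2}-\frac{\ch_2}N$ and $n_\gamma:=N^2(2\Delta-1)+1$. Let $M_\gamma$ be the moduli space of Gieseker semistable sheaves. Let $I_\gamma$ be the Euler number of its intersection cohomology if it contains a stable sheaf, and zero otherwise. With $e(x):=e^{2\pi ix}$ and $q:=e(\tau)$, put
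\[
J_\gamma:=\sum_{m\mid\gamma}\frac{(-1)^{n_\gamma-n_{\gamma/m}}}{m^2}I_{\gamma/m},
\qquad
f_{N,d}(\tau):=\sum_{\ch_2}J_\gamma\, q^{N\Delta-\frac N8}.
\]
By \cite{MM}, $J_\gamma$ is Joyce's Euler characteristic invariant. We have $f_{1,d}=\eta^{-3}$, and $\frac13\eta^6f_{2,d}$ generates Hurwitz class numbers. The function $f_{3,d}$ is mock modular of depth two \cite{Ma}, and Bringmann and Nazaroglu \cite{BN} used this to find an exact formula for its coefficients.

These results treat one rank at a time. Physics suggests that all ranks are parts of one object, on which S-duality acts without anomaly. This object is the hyperk\"ahler Coulomb branch of a five-dimensional theory on a torus of modulus $\tau$. Vafa--Witten invariants should enter its metric as instanton corrections \cite{HV,AP,ABL}, through integral equations of the type introduced by Gaiotto, Moore, and Neitzke \cite{GMN}. The non-holomorphic completions arise when such equations are expanded order by order at large volume \cite{AMP}. This leaves open whether the sum over all ranks converges, whether it is exactly S-duality invariant, and whether it describes a complete metric. In this paper we answer all three questions positively for $\IP^2$, by identifying the metric.

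Fix $\tau=\tau_1+i\tau_2$ with $\tau_2>0$, and let $\Lambda:=\IZ\tau+\IZ$. Let $E\subset\IP^2$ be a cubic isomorphic to $\IC/\Lambda$, with coordinate $v$, and let $X:=\IP^2\setminus E$. Let $\Omega$ be the holomorphic $2$-form on $X$ with polar part $dv\wedge\frac{dw}{2\pi iw}$, where $w$ is a local equation of $E$. Tian and Yau \cite{TY} proved that $X$ has a complete exact K\"ahler form $\omega$ with $2\omega^2=\Omega\wedge\overline\Omega$. The metric is encoded by the family of holomorphic symplectic forms
\[
\Omega_\zeta:=\Omega-2i\zeta\omega+\zeta^2\overline\Omega\qquad(\zeta\in\IC).
\]
The proof of existence is not constructive. It is known that $\omega$ is exponentially close to an explicit model at infinity \cite{He,HSVZ1}, and we determine the difference exactly.

Our formula requires some notation. Let $x,y,z,\theta$ be real coordinates with $z>z_0$, and write $\xi:=x+iy$ and $Z:=y+iz$. Let $M$ be the quotient by
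\begin{equation}\label{deck}
\theta\mapsto\theta+1,\qquad \xi\mapsto\xi+1,\qquad
(\xi,\theta)\mapsto\left(\xi+\tau,\theta-9x-\tfrac92\tau_1\right).
\end{equation}
We use $\zeta$ and $t:=\frac{1+i\zeta}{1-i\zeta}$ interchangeably. With $[c,A]:=c+\frac i2\left(At^{-1}+\overline At\right)$, set
\[
\tau(t):=[\tau_1,\tau_2],\qquad v_0(t):=[x,Z],\qquad u_0(t):=\left[\theta,-\tfrac{9Z^2}{2\tau_2}\right].
\]
The Vafa--Witten partition functions enter through
\[
X_{N,d}(v,u;\tau):=f_{N,d}(\tau)\,e\left(Nu+3dv-\frac{d^2\tau}{2N}\right).
\]
For $\mu\in\IQ$, let $\ell_\mu$ be the ray from $0$ to $\infty$ in the direction $3z+i(\mu\tau_2-3y)$, and let
\[
I_\mu[g](t):=\frac1{8\pi^2}\int_{\ell_\mu}\frac{t'+t}{t'-t}\,g(t')\frac{dt'}{t'},
\qquad
\mathcal I_\mu[g](t):=I_\mu[g](t)+\overline{I_\mu[g](-1/\bar t\,)}.
\]
Let $\GW_j=3,-\frac{45}8,\frac{244}9,\dots$ be the genus zero Gromov--Witten invariants of local $\IP^2$. For $\lambda=m\tau+n\in\Lambda\setminus\{0\}$ and $j=\gcd(m,n)$, define
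\[
\zeta_\lambda:=\frac{i\lambda}{|\lambda|},\qquad
e_\lambda:=(-1)^{m+n}e\left(\frac{3\im(\bar\lambda\xi)+3i|\lambda|z}{\tau_2}\right),\qquad
c_\lambda:=\frac{3\tau_2\,j^3\GW_j}{8\pi^2i|\lambda|^2},
\]
\[
P[v](\zeta):=\sum_{\lambda\ne0}c_\lambda e_\lambda\, e\big(-3m(v-v_0)(\zeta_\lambda)\big)\frac{\zeta_\lambda+\zeta}{\zeta_\lambda-\zeta}.
\]
We consider the following equations for functions $v(t)$ and $u(t)$, in which $X_{N,d}$ is evaluated at $(v(t'),u(t');\tau(t'))$:
\begin{equation}\label{TBA}
v=v_0+\sum_{N\ge1}\sum_{d\in\IZ}N\,\mathcal I_{d/N}[X_{N,d}],\qquad
u=u_0+P[v]-\sum_{N\ge1}\sum_{d\in\IZ}3d\,\mathcal I_{d/N}[X_{N,d}].
\end{equation}

\begin{thm}\label{main}
Let $z_0$ be sufficiently large. Then the iteration of \eqref{TBA}, started at $(v_0,u_0+P[v_0])$, converges to a solution $(v,u)$. There is a diffeomorphism from $M$ onto the complement of a compact subset of $X$ under which the Tian--Yau structure is given by
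\[
\Omega-2i\zeta\omega+\zeta^2\overline\Omega=(1+\zeta^2)\,dv\wedge du .
\]
Here $t$ lies off the rays $\pm\ell_\mu$ and the imaginary axis, and $t$ and the rays are held fixed in the differentiation.
\end{thm}

The diffeomorphism is explicit as well. It is given by three theta functions which count sheaves (Theorem \ref{germ}). We record two consequences.

\begin{cor}\label{cor}
\textup{(1)} Let $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\mathrm{SL}_2(\IZ)$. The metrics defined by \eqref{TBA} for $\tau$ and for $\frac{a\tau+b}{c\tau+d}$ are isometric near infinity, up to the factor $|c\tau+d|$.

\textup{(2)} Up to an error $O(z^Ce^{-9\pi z^2/\tau_2})$, the Tian--Yau metric is the Gibbons--Hawking metric with potential
\[
\frac{9z}{\tau_2}+\frac9{4\pi}\sum_{\lambda\ne0}\frac{j^3\GW_j}{|\lambda|}e_\lambda .
\]
\end{cor}

\begin{rem}
The function $f_{N,d}$ first contributes at order $e^{-9\pi Nz^2/\tau_2}$. Thus every Vafa--Witten term lies beyond all orders of the expansion in part (2). We do not claim that the iteration converges on the compact core of $X$, where the metric is determined by analytic continuation.
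\end{rem}

The shape of \eqref{TBA} comes from physics. The integrals are those of \cite{GMN,AMP}, with contours arranged by slope, and $P$ is the rigid analogue of the resummed instantons of \cite{RRSTV,AS}. Hyperk\"ahler metrics have been constructed rigorously from Riemann--Hilbert problems in \cite{Ga,FZ}. Our main task is different, namely to show that such a metric equals one produced by the Monge--Amp\`ere equation. The mathematical work closest to our first step is that of Mizuno \cite{Mi}. Following a statement of Gross, Hacking, and Keel \cite{GHK}, Mizuno compactifies mirrors of $q$-Painlev\'e surfaces by an elliptic curve, and deduces mock modularity of log Gromov--Witten series from normal forms of its neighborhood. For the relation of these series to sheaves on $\IP^2$, see \cite{Ar}. The embedding in Theorem \ref{germ} is the sheaf-theoretic counterpart of that compactification. We prove it directly, together with an exact normalization that the metric requires.

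The paper is organized as follows. In Section \ref{sec2} we bound $f_{N,d}$ uniformly in $N$. In Section \ref{sec3} we show that the wall-crossing maps built from the $f_{N,d}$ glue to a neighborhood of $E$ in $\IP^2$. In Section \ref{sec4} we solve \eqref{TBA}, which gives a second Ricci-flat form $\omega+i\del\bar\del\ph$ near infinity. No maximum principle is available to prove $\ph=0$, because $\ph$ is only defined near infinity. Instead, we show in Section \ref{sec5} that a nonzero $\ph$ has a leading term. In Section \ref{sec6} we exclude every possible leading term by comparing the complex structures with $\zeta\ne0$. Section \ref{sec7} contains two examples.

\section{Bounds for Vafa--Witten invariants}\label{sec2}

Throughout, $C$ and $\delta$ are positive constants which may change from line to line.

\begin{lem}\label{growth}
There is an absolute constant $C$ such that
\[
\sum_{\ch_2}|J_\gamma|\,|q|^{N\Delta-\frac N8}\le\exp\left(CN\left(\tau_2+\tau_2^{-1}\right)\right).
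\]
\end{lem}

\begin{proof}
We use Beauville's diagonal argument \cite{Be}; compare \cite{KLMP}. Suppose that $M_\gamma$ contains a stable sheaf, so that it is irreducible of dimension $n_\gamma$. For $l\gg0$, consider pairs $(G,s)$ with $G$ semistable of class $\gamma$, where $s\in H^0(G(l))$ lies in no proper subsheaf with the same reduced Hilbert polynomial. They have a smooth projective fine moduli space $\mathcal P$, which maps onto $M_\gamma$ \cite[Section 3.2]{MM}. By the decomposition theorem, $IH^k(M_\gamma)$ embeds in $H^k(\mathcal P)$.

For two pairs we have $\mathrm{Ext}^2(G,G')=0$. Hence the shifted cone of $\IC\oplus R\mathrm{Hom}(G,G')\to H^0(G'(l))$ is represented on $\mathcal P\times\mathcal P$ by a map of vector bundles $K^0\to K^1$. Its kernel at a point is the space of morphisms of pairs. This is nonzero exactly on the diagonal, which has the expected codimension $\operatorname{rk}K^1-\operatorname{rk}K^0+1$. By the Porteous formula, a Chern class of $K^1-K^0$ is a nonzero multiple of the diagonal. So $H^*(\mathcal P,\IQ)$ is generated by the K\"unneth components of the Chern character of the universal sheaf.

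There are at most three of these in each positive even degree, so $\dim H^k(\mathcal P)\le e^{C\sqrt k}$. We only need $k\le2n_\gamma$, and therefore $|J_\gamma|\le\exp(CN\sqrt{\Delta+1})$. Now $\Delta\ge0$, and $N\Delta$ runs through a coset of $\IZ$. The lemma follows from $C\sqrt\Delta\le\pi\tau_2\Delta+C^2/\tau_2$.
\end{proof}

\section{Wall-crossing and the neighborhood of the cubic}\label{sec3}

In this section $v$ and $u$ are complex variables modulo $\IZ$. We write $w:=e(u)$ and $\|w\|:=|w|\exp(-9\pi(\im v)^2/\tau_2)$. For $\mu\in\IQ$, define
\[
W_\mu(v,u):=\Bigg(v-\frac1{2\pi i}\sum_{d/N=\mu}NX_{N,d},\ \ u+\frac1{2\pi i}\sum_{d/N=\mu}3dX_{N,d}\Bigg).
\]
This map fixes each $X_{N,d}$ with $d/N=\mu$. It is thus a Hamiltonian flow, and it preserves $dv\wedge du$. For irrational $\sigma<\sigma'$, let $W_{\sigma',\sigma}$ be the composition of the $W_\mu$ with $\sigma<\mu<\sigma'$, smaller slopes first, and let $W_{\sigma,\sigma'}$ be its inverse. By Lemma \ref{growth}, for bounded $v$ and small $w$ these maps change $v$ and $u$ by power series whose terms have total absolute value $O(|w|)$. The map
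\[
T(v,u):=\left(v+\tau,u-9v-\tfrac92\tau\right)
\]
satisfies $X_{N,d+3N}\circ T=X_{N,d}$ and $TW_\mu=W_{\mu+3}T$.

For each irrational $\sigma$, take a copy of the germ of $(\IC/\IZ)\times\IC$ along $w=0$, and call it chart $\sigma$. Glue chart $\sigma$ to chart $\sigma'$ by $W_{\sigma',\sigma}$, and also to chart $\sigma+3$ by $T$. We obtain the germ $U_\tau$ of a surface along $E=\IC/\Lambda$, with the $2$-form $dv\wedge du$. The normal bundle has degree $9$, and $\|w\|$ is a Hermitian norm on it with translation invariant curvature.

A Hermitian norm on the normal bundle of a plane cubic extends to a function $\nu$ on $\IP^2$, the norm of a section defining the cubic. We call the norm \emph{balanced} if $\int_{\nu\ge r}\Omega\wedge\overline\Omega$ is a constant multiple of $\log r$, up to $o(1)$ as $r\to0$. Every norm has exactly one balanced multiple. Finally, let $\Xi_n:=e(-\frac u3-nv+\frac{n^2\tau}6)$.

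\begin{thm}\label{germ}
On the triple cover of $U_\tau\setminus E$ defined by $w^{1/3}$ there are holomorphic functions
\[
\Phi_i=\sum_{n\equiv i\ (\mathrm{mod}\ 3)}\Xi_n+O\big(w^{2/3}\big)\qquad(i=0,1,2),
\]
holomorphic in $\tau$, such that $[\Phi_0:\Phi_1:\Phi_2]$ identifies $U_\tau$ with the germ of $\IP^2$ along a cubic $F_\tau=0$. It takes $dv\wedge du$ to $\Omega$, the function $F_\tau(\Phi)$ is a nonzero constant, and $\|w\|$ is balanced.
\end{thm}

\subsection{Theta functions from sheaves}
We count sheaves on a reducible divisor in a threefold, in the spirit of \cite{NY,To}. Let $\pi:Y\to\IP^2$ be a general Calabi--Yau Weierstrass fibration, and let $H$ be the pullback of the hyperplane class. The zero section $S\cong\IP^2$ has normal bundle $\mathcal O(-3)$. For a general line $L$, the smooth surface $D:=\pi^{-1}(L)$ meets $S$ transversally in $L$.

Let $\mathcal A$ be the category of pure two-dimensional sheaves supported set-theoretically on $S$. Its objects have a class $(N,d,\ch_2)$ and a slope $d/N$. A slope semistable $G\in\mathcal A$ is a sheaf on $S$, since the map $G\to G(S)$ lowers the slope and hence vanishes.

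Fix $i$. A pure two-dimensional sheaf $\cF$ is \emph{framed} if it is isomorphic to $\mathcal O_D((i+2)H)$ away from $S$ and finitely many points. Its largest subsheaf supported on $D$ then has the form $\mathcal J\otimes\mathcal O_D((i+2)H+jS)$, with $\mathcal J\subset\mathcal O_D$ of finite colength. Let $F^+\in\mathcal A$ be the quotient by this subsheaf, and let $F^-$ be the largest subsheaf of $\cF$ in $\mathcal A$. As $\cF/F^-$ is an $\mathcal O_D$-module, we have $F^+(-H)\subset F^-\subset F^+$.

We call $\cF$ \emph{$\sigma$-stable} if the Harder--Narasimhan slopes of $F^-$ are less than $\sigma$ and those of $F^+$ are greater than $\sigma$. The slopes of $F^+$ then lie in $(\sigma,\sigma+1)$. Moreover $\cF$ is simple, because up to a scalar any endomorphism factors through a map $F^+\to F^-$.

Attach the monomial $e(Nu+3dv-(\ch_2+\frac N8)\tau)$ to a class on $S$, and the monomial $\Xi_n$ with $n=i-3j$ to $\mathcal O_D((i+2)H+jS)$. Extend this multiplicatively. This is consistent, because $\Xi_n/\Xi_{n+3}$ is the monomial of $\mathcal O_L(n+2)$. By Bogomolov's inequality, if $\cF$ is $\sigma$-stable and $F^+$ has rank $N$, then the exponent of $q$ is at least $\frac{n^2}6+\operatorname{colength}\mathcal J-O_{N,\sigma}(1)$. For given $N$ and bounded exponent of $q$, these sheaves form a bounded family.

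Let $\Phi^\sigma_i$ be the generating series of the Euler numbers of the moduli spaces of $\sigma$-stable sheaves, multiplied by $\prod_{l\ge1}(1-q^l)^{\chi(D)}$. By G\"ottsche's formula, its part with $N=0$ is $\sum_{n\equiv i}\Xi_n$.

\begin{lem}\label{wall}
As formal series, $\Phi_i^{\sigma'}\circ W_{\sigma',\sigma}=\Phi_i^\sigma$ and $\Phi_i^{\sigma+3}\circ T=\Phi_i^\sigma$.
\end{lem}

\begin{proof}
The second identity follows by tensoring with $\mathcal O_Y(-S)$.

For the first, let $\sigma<\sigma'$. Consider framed sheaves for which $F^-$ has slopes below $\sigma'$ and $F^+$ has slopes above $\sigma$. Let $\mathcal B\subset\mathcal A$ consist of the objects with all slopes in $(\sigma,\sigma')$. Truncating the Harder--Narasimhan filtration of $F^-$ at $\sigma$ gives a unique subsheaf in $\mathcal B$ with $\sigma$-stable quotient. Truncating that of $F^+$ at $\sigma'$ gives a unique quotient in $\mathcal B$ with $\sigma'$-stable kernel. All such extensions occur. In the Hall algebra of $Y$ we therefore have
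\[
1_{\mathcal B}*1_{\sigma\text{-stable}}=1_{\sigma'\text{-stable}}*1_{\mathcal B},\qquad 1_{\mathcal B}=\prod_\mu\exp(\epsilon_\mu).
\]
Here slopes decrease from left to right, and $\exp(\epsilon_\mu)$ is the class of all slope semistable sheaves of slope $\mu$.

We use Joyce's theorems as stated in \cite[Section 3]{JS}. The elements $\epsilon_\mu$, and classes of simple sheaves, lie in a Lie subalgebra. On it, the Euler characteristic is a morphism to the Lie algebra with bracket $[x^\alpha,x^\beta]=\chi(\alpha,\beta)x^{\alpha+\beta}$. It sends $\epsilon_\mu$ to $\sum_{d/N=\mu}X_{N,d}$. Indeed, slope and Gieseker stability give the same invariants, because $\chi$ vanishes on classes of equal slope.

Let $\gamma=(N,d,\ch_2)$. By Riemann--Roch, $\chi(\gamma,\gamma')=3(Nd'-dN')$, and the pairing of $\gamma$ with the class attached to $\Xi_n$ is $d-nN$. In both cases the pairing with a class whose monomial is $e(ru+kv+l\tau)$ equals $kN-3rd$. So $\exp(\operatorname{ad}\epsilon_\mu)$ acts as composition with $W_\mu^{-1}$, which gives the claim.
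\end{proof}

\begin{lem}\label{conv}
The series $\Phi_i^\sigma$ converges absolutely for bounded $v$ and small $w$, locally uniformly in $\tau$.
\end{lem}

\begin{proof}
We have $e(ru+kv)\circ T^{\pm1}=e(ru+(k\mp9r)v)\,q^{\pm k-9r/2}$. Let $\Pi_+$ keep the monomials with $r>0$, $k\ge0$, and let $\Pi_-$ keep those with $r>0$, $k<0$. Lemma \ref{wall} gives
\[
\Phi_i^\sigma=\sum_{n\equiv i}\Xi_n+\mathcal L\Phi_i^\sigma,\qquad
\mathcal Lg:=\sum_\pm\Pi_\pm\left(g\circ W_{\sigma,\sigma\pm3}\circ T^{\pm1}\right).
\]
Fix $R\ge1$. Give $e(ru+kv+l\tau)$ the norm $\eps^rR^{|k|}|q|^l$, and use the resulting $\ell^1$-norm.

Start with a monomial with exponents $(r_0,k_0)$, and put $n_0:=|r_0|+|k_0|$. Composition with $W_{\sigma,\sigma\pm3}$ multiplies it by $1$ plus a series of norm at most $e^{C\eps n_0}-1$. The new exponents satisfy $|k-k_0|\le C(r-r_0)$. Such a term survives $T^{\pm1}$ and $\Pi_\pm$ only if $\pm k\ge9r\ge6$. In that case $n_0\le C|k|$, and its norm is multiplied by at most $|q|^{|k|/2}$. The original monomial survives for at most one sign. Hence
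\[
\|\mathcal L\|\le|q|^3+2\sup_{n_0}|q|^{n_0/C}\left(e^{C\eps n_0}-1\right)<1
\]
for small $\eps$. Each application of $\mathcal L$ raises either the exponent of $w$, or that of $q$ by at least $3$. So $\Phi_i^\sigma$ equals its Neumann series, which converges.
\end{proof}

\subsection{Proof of Theorem \ref{germ}}
By Lemmas \ref{wall} and \ref{conv}, $[\Phi]$ is a holomorphic map $U_\tau\to\IP^2$. On $E$ it is the embedding by theta functions of order three, with a flex at $v_*:=\frac{1+\tau}2$.

Suppose that $\tilde v=v+wA_\sigma(v)+O(w^2)$ defines, to first order in $w$, a meromorphic retraction of $U_\tau$ onto $E$. When $\sigma$ increases past an integer $d$, the function $A_\sigma$ increases by $\frac1{2\pi i}\eta^{-3}e(3dv-\frac{d^2\tau}2)$. Let $\vartheta(v):=\sum_{n\in\IZ}e(-3nv+\frac{n^2\tau}2)$. Then $\vartheta/w$ is $T$-invariant, so $(\vartheta A_{\sigma+3})(v+\tau)=(\vartheta A_\sigma)(v)$. Integrating around a period parallelogram gives
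\begin{equation}\label{res}
\sum\operatorname{Res}\,\vartheta A_\sigma\,dv=\frac3{(2\pi i)^2\eta^3}.
\end{equation}

In particular there is no holomorphic first order retraction. So the map of normal bundles induced by $[\Phi]$ is nonzero. Both have degree $9$, hence it is an isomorphism and $[\Phi]$ is an open embedding. Holomorphic functions near a plane curve are constant. Applying this to $F_\tau(\Phi)$ and to $(dv\wedge du)/\Omega$ proves everything except the last claim.

Write the cubic as $\mathsf y^2=p(\mathsf x)$, with $v_*$ at infinity. A point $(\mathsf x,\mathsf y)$ determines a point $\tilde v=(\mathsf x,\tilde{\mathsf y})\in E$, where the sign of $\tilde{\mathsf y}$ is chosen so that $s:=\frac{\mathsf y-\tilde{\mathsf y}}{\mathsf y+\tilde{\mathsf y}}$ has $|s|<1$. Up to null sets this identifies $X$ with $E\times\{0<|s|<1\}$, and $\Omega=d\tilde v\wedge\frac{ds}{2\pi is}$. Write $s=wB(v)+O(w^2)$. The function $\log(\nu/|s|)$ has only logarithmic singularities. By dominated convergence, $\|w\|$ is therefore balanced if and only if $\log(|wB|/\|w\|)$ has mean zero on $E$.

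Let $v':=v-v_*$. We have $wB\sim(\mathsf y^2-p)/4\mathsf y^2$, and $\vartheta$ vanishes at the nine flexes. Comparing divisors gives
\[
\vartheta B=c\,\big(\wp(v')-\wp(2v')\big)=c\,\frac{4\pi^2\eta^6\,\theta_1(3v')}{\theta_1(v')\theta_1(2v')^2}
\]
for a constant $c$, where $\theta_1$ is the odd Jacobi theta function. To find $c$ we apply \eqref{res} to $\tilde v$.

At each of the three zeros $v_j$ of $\mathsf y$, the function $\mathsf y$ is a coordinate on $E$ and $\tilde{\mathsf y}=\mathsf y(1-2s+\cdots)$. Thus $A_\sigma\sim-2(v-v_j)B$, and the residue is $\frac c2$. At $v_*$, the coordinate $\mathsf x/\mathsf y$ gives $A_\sigma\sim2v'B$, and the residue is $\frac{3c}2$. Hence $|c|=(4\pi^2|\eta|^3)^{-1}$.

By the triple product formula, $\log|\theta_1(v)|-\pi(\im v)^2/\tau_2$ has mean $\log|\eta|$. So does $\log|\vartheta(v)|-9\pi(\im v)^2/\tau_2$. The mean in question is thus
\[
\log|c|+\log\left(4\pi^2|\eta|^6\right)-2\log|\eta|-\log|\eta|=0.\qquad\qed
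\]

\section{The integral equations}\label{sec4}

From now on $\tau$ is fixed and $a:=18\pi/\tau_2$. We keep $x$ and $y$ in a bounded set containing a fundamental domain. All $O$-estimates for functions and forms on $M$ include derivatives of every order. We call a quantity \emph{Gaussian} if it is $O(z^Ce^{-az^2/2})$.

\subsection{The model}
Let $V:=9z/\tau_2$ and $\Theta:=d\theta+\frac{9y}{\tau_2}dx$. We have
\begin{equation}\label{v0}
v_0=\frac{\xi+2i\zeta z+\zeta^2\bar\xi}{1+\zeta^2},\qquad
u_0=\theta+\frac{9i}{2\tau_2}\cdot\frac{(z^2-y^2)(1-\zeta^2)-4\zeta yz}{1+\zeta^2},\qquad
\tau(t)=\frac{\tau+\zeta^2\bar\tau}{1+\zeta^2}.
\end{equation}
It follows that $\Omega^0_\zeta:=(1+\zeta^2)dv_0\wedge du_0=\Omega^0-2i\zeta\omega^0+\zeta^2\overline{\Omega^0}$, where
\[
\Omega^0=d\xi\wedge(\Theta+iVdz),\qquad\omega^0=Vdx\wedge dy+\Theta\wedge dz=i\del\bar\del\left(6z^3/\tau_2\right).
\]
This is the Calabi model on the normal bundle $\mathcal O_E(9v_*)$. Its metric is $g_0=V(|d\xi|^2+dz^2)+V^{-1}\Theta^2$. For $|\zeta|<1$, that is $\re t>0$, set $\rho:=\frac{1+|\zeta|^2}{1-|\zeta|^2}=\frac{1+|t|^2}{2\re t}$. With the norm taken for the modulus $\tau(t)$, a direct computation gives
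\begin{equation}\label{norm}
\|e(u_0)\|=e^{-a\rho z^2/2},\qquad\tau_2/\rho\le\im\tau(t)\le\tau_2\rho .
\end{equation}
We also let $\Omega^{\rm GH}_\zeta:=(1+\zeta^2)\,dv_0\wedge d(u_0+P[v_0])$.

\subsection{The solution}
\begin{prop}\label{solve}
For large $z_0$ the iteration of \eqref{TBA} converges, and the following hold.

\textup{(1)} We have $\Omega'_\zeta:=(1+\zeta^2)dv\wedge du=\Omega'-2i\zeta\omega'+\zeta^2\overline{\Omega'}$ for closed forms $\Omega',\omega'$ on $M$, with $\omega'$ real and $2\omega'^2=\Omega'\wedge\overline{\Omega'}$.

\textup{(2)} For $|\zeta|\le1/z$ the solution defines a map $\pi_\zeta$ to $U_{\tau(t)}$. In a fixed chart it is holomorphic in $\zeta$ and differs from $(v_0,u_0+P[v_0])$ by a Gaussian term. In particular, the coefficients of $\Omega'_\zeta-\Omega_\zeta^{\rm GH}$ are Gaussian.

\textup{(3)} The map $[\Phi]\circ\pi_0$ is a diffeomorphism from $M$ onto the complement of a compact subset of $X$. Under it, $\Omega'=\Omega$ and $\omega'=i\del\bar\del\cK'$ with $\cK'=6z^3/\tau_2+O(e^{-\delta z})$.
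\end{prop}

\begin{proof}
We allow any system of rays $\ell_\mu$ whose angles $\alpha_\mu\in(-\frac\pi2,\frac\pi2)$ increase with $\mu$ and satisfy
\begin{equation}\label{adm}
|3z\sin\alpha_\mu+(3y-\mu\tau_2)\cos\alpha_\mu|\le A,
\end{equation}
for a fixed constant $A$. The left side vanishes for the rays of the introduction, so those rays remain allowed at nearby points of $M$. We have
\[
\left|e\left(Nu+3dv-\tfrac{d^2\tau}{2N}\right)\right|=\|w\|^N\exp\left(\frac{\pi N\left(3\im v-\frac dN\im\tau\right)^2}{\im\tau}\right).
\]
Write $v=v_0+v_1$ and $u=u_0+P[v]+u_1$, and suppose that $|v_1|,|u_1|\le1/z$. The numbers $\GW_j$ grow at most exponentially (see \eqref{mirror}), so $|P[v]|\le C\rho e^{-\delta z}$. On $\ell_\mu$ we have $|\mu|\le Cz\rho$. Therefore Lemma \ref{growth}, \eqref{norm}, and \eqref{adm} give
\begin{equation}\label{small}
|X_{N,d}|\le\exp\left(-N\rho\left(\tfrac12az^2-C\right)\right)\qquad\text{on }\ell_{d/N}.
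\end{equation}
Derivatives along the ray, with respect to the point of $M$, or with respect to $(v_1,u_1)$ only cost powers of $N$, $z$, and $\rho$. At most $CNz\rho_0$ rays of rank $N$ meet the region $\rho\le\rho_0$.

Parametrize rays by $s=\log|t|$. For a function $g$ of $t$, let $\|g\|$ be the supremum of $\|g\|_{L^\infty}+\|\del_sg\|_{L^2}$ over all rays from the origin. The kernel of $I_\mu$ from one ray to another is a multiple of $\coth\frac{s+i\alpha}2$ with $|\alpha|\le\pi$. This is $\frac2{s+i\alpha}$, which is a uniformly bounded convolution kernel on $L^2$, plus a bounded function with integrable derivative. Hence $\|\mathcal I_\mu[g]\|\le C(\|g\|_{L^1}+\|g\|_{H^1})$ uniformly in $\mu$. On $\ell_\mu$ itself either boundary value may be used, since the terms of slope $\mu$ cancel in $Nu+3dv$.

It follows that \eqref{TBA} is a contraction on the ball $\|v_1\|,\|u_1\|\le1/z$. Its fixed point is Gaussian. Both $v$ and $u$ satisfy $g(-1/\bar t\,)=\overline{g(t)}$. The same holds for the \emph{truncated} systems, which keep finitely many $(N,d)$ and finitely many pairs $\pm\lambda$. Their solutions converge to $(v,u)$, with all derivatives on $M$.

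Consider a truncated system. By the Plemelj formula, $(v,u)$ jumps by $W_\mu$ when $t$ crosses $\ell_\mu$ counterclockwise, and by the conjugate map across $-\ell_\mu$. So it continues analytically a little beyond each ray. If a ray is rotated slightly, the continuation solves the new system by Cauchy's theorem. It is still small, so it is the fixed point. Any two allowed systems of rays are connected by interpolating angles. Hence $dv\wedge du$ does not depend on the rays.

Since $W_\mu$ is symplectic, $\Omega'_\zeta$ has no jumps. It has no pole at $\zeta_\lambda\ne\pm i$, because the residue of $u$ there is a holomorphic function of $v(\zeta_\lambda)$. At $t=0$, that is $\zeta=i$, we have $v=\frac{iZ}{2t}+O(1)$ and $u=\frac{iZ_D}{2t}+O(1)$. Here $Z_D$ is a truncation of
\begin{equation}\label{ZD}
Z_D(Z):=-\frac{9Z^2}{2\tau_2}-\frac{3\tau_2}{4\pi^2}\sum_{j\ge1}(-1)^jj\,\GW_j\,e\left(\frac{3jZ}{\tau_2}\right).
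\end{equation}
As $dZ\wedge dZ_D=0$, the form $\Omega'_\zeta$ is regular at $\zeta=i$, and likewise at $-i$. It is $O(\zeta^2)$ at infinity, so it is a quadratic polynomial. These facts pass to the limit. Reality and $\Omega'_\zeta\wedge\Omega'_\zeta=0$ give the form stated in (1). The maps \eqref{deck} act on solutions by integer shifts and by $T$, so $\Omega'_\zeta$ descends to $M$.

For (2), only slopes in a bounded interval have rays meeting $|\zeta|\le1/z$. Regard $(v(t),u(t))$ as a point of chart $\sigma$ if $t$ lies between the rays of slope less than $\sigma$ and those of slope greater than $\sigma$. Moving it to a fixed chart removes the jumps, and changes it by a Gaussian term. This proves (2) for truncated systems, and hence in the limit.

By (2), $\pi_0$ is exponentially close to $(v_0,u_0)|_{\zeta=0}$. Together with Theorem \ref{germ} this gives the diffeomorphism in (3), and $\Omega'=\Omega$. Let a dot denote $\del_\zeta$ at $\zeta=0$. The gluing maps depend on $\zeta$ only through $\tau(t)$, and $\dot\tau=0$. So $\alpha:=\dot v\,du-\dot u\,dv$ is a global $(1,0)$-form, and $d\alpha=-2i\omega'$. Its real part is closed and equals $-d(6z^3/\tau_2)+O(e^{-\delta z})$. Integrating the error from infinity gives $\re\alpha=-d\cK'$, with $\cK'$ as stated. Then $\alpha=-2\del\cK'$, and so $\omega'=i\del\bar\del\cK'$.
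\end{proof}

\section{Bounds for harmonic functions}\label{sec5}

The Laplacian of $g_0$ is given by
\[
V\Delta_0=\del_z^2+V^2\del_\theta^2+\left(\del_x-\tfrac{9y}{\tau_2}\del_\theta\right)^2+\del_y^2 .
\]
Let $\Sigma_R:=\{z=R\}$, with the measure $dx\,dy\,d\theta$. There is an orthonormal basis $Y_j$ of functions on it, with $\theta$-dependence $e(N_j\theta)$, on which $V\Delta_0$ acts as
\[
\del_z^2-p_j,\qquad p_j:=a^2N_j^2z^2+b_j .
\]
If $N_j=0$, then $Y_j$ is a character of $\IC/\Lambda$ and $b_j\ge0$. Otherwise $Y_j$ lies in a Landau level $n\ge0$, of dimension $9|N_j|$, and $b_j=a|N_j|(2n+1)$. In the latter case there is a solution $U_j$ of $U''=p_jU$ that is $e^{a|N_j|z^2/2}$ times a polynomial of degree $n$. Let $\mathcal H_N$ be the span of the $U_jY_j$ with $N_j=-N$. Given a function $\ph$, we define the flux
\[
\mathfrak F_R(b):=\int_{\Sigma_R}(b\,\del_z\ph-\ph\,\del_zb).
\]

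\begin{prop}\label{lead}
Let $\ph=O(e^{-\delta z})$ be real and harmonic for a metric $g_0+O(e^{-\delta z})$. Suppose that $\ph$ does not vanish identically near infinity. Then one of the following holds.

\textup{(a)} For some $m>0$ we have $\ph=e^{-mz}Y(\xi)+O(e^{-(m+\delta)z})$, where $Y\ne0$ is a function on $\IC/\Lambda$ with $(\del_x^2+\del_y^2)Y=-m^2Y$.

\textup{(b)} For some $N\ge1$ we have $\ph=O(z^Ce^{-aNz^2/2})$, and there is $b\in\mathcal H_N$ such that $\mathfrak F_R(b)$ does not tend to $0$ as $R\to\infty$.
\end{prop}

\begin{proof}
We use a frequency function, as in \cite{GL}. Let $\eps$ stand for any bound $Ce^{-\delta z}$. Flowing along the gradient of $z$ changes coordinates by $O(e^{-\delta z})$, which does not affect the claim. It brings the Dirichlet form to the shape $\int(\beta\ph_z^2+G(d\ph))\,dz\,dx\,dy\,d\theta$. Here $\beta=1+O(\eps)$, the form $G$ is tangential, and $\del_zG(d\ph)=\frac2zV^2\ph_\theta^2+O(\eps)G(d\ph)$. Define
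\[
H:=\int_{\Sigma_z}\beta\ph^2,\qquad D:=-\int_{\Sigma_z}\beta\ph\ph_z,\qquad B:=\int_{\Sigma_z}\left(\beta\ph_z^2-G(d\ph)\right),\qquad\kappa:=\frac DH .
\]
Then $D$ is the energy beyond $\Sigma_z$, so $D,H>0$. Differentiating and using the equation, we find
\begin{equation}\label{rellich}
H'=-2D+O(\eps H),\qquad B=\int_z^\infty\frac2s\int_{\Sigma_s}V^2\ph_\theta^2\,ds+O(\eps D).
\end{equation}
By Cauchy--Schwarz, $D'=B-2\int\beta\ph_z^2\le B-2D^2/H$. Thus
\begin{equation}\label{freq}
\kappa'\le B/H+\eps\kappa .
\end{equation}

\emph{The decay is at most Gaussian.} By \eqref{rellich}, $B\ge-\eps D$. Integrating this shows that the tangential part of the energy $D$ is at most $(\frac12+\eps)D$. Hence $B\le(\frac1z+\eps)D$, and $(\log\frac\kappa z)'\le\eps$. So $\kappa/z$ has a finite limit $\ell\ge0$, and $\kappa\ge\ell z-\eps$. In particular $H\le Ce^{-\ell z^2}$, and $H$ changes by a bounded factor on intervals of length $1/z$. Interior estimates now bound each derivative of $\ph$ on $\Sigma_z$ by $z^C\sqrt H$. Consequently $|V\Delta_0\ph|\le\eps\sqrt H$.

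\emph{The rate is quantized.} Let $N:=\lfloor\ell/a\rfloor$, and choose $\ell<\ell'<\ell''<a(N+1)$. Let $h(z)$ be the $L^2(\Sigma_z)$-norm of the part of $\ph_\theta$ with $|N_j|>N$. For large $z$ and $|s-z|\le1$, we have $h''\ge(\ell''z)^2h-\eps\sqrt H$ weakly, and $\sqrt{H(s)}\le Ce^{\ell'z|s-z|}\sqrt{H(z)}$. The Green's function of $\del_s^2-(\ell''z)^2$ on this interval gives $h(z)\le\eps\sqrt{H(z)}$. By \eqref{rellich} and $aNz\le\kappa+\eps$, we get
\[
B\le\int_z^\infty2a^2N^2sH\,ds+\eps H\le aN\int_z^\infty2D\,ds+\eps H\le(aN+\eps)H .
\]
So $\kappa'\le aN+\eps$ by \eqref{freq}. It follows that $\ell=aN$, and that $\kappa-aNz$ has a limit $m\ge0$. Thus
\begin{equation}\label{size}
\sqrt H=\exp\left(-\tfrac12aNz^2-mz+o(z)\right).
\end{equation}

If $N=0$, then $m>0$. Up to $O(e^{-(m+\delta)z})$, the function $\ph$ is independent of $\theta$ and solves the flat Laplace equation. Separation of variables gives (a).

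\emph{The case $N\ge1$.} Suppose that $\mathfrak F_R(b)\to0$ for all $b\in\mathcal H_N$. Write $\ph=\sum_j\ph_j(z)Y_j$, and let $\psi:=\frac12aNz^2+(m+\delta)z$ with $\delta$ small. Then $h_j:=\ph_j''-p_j\ph_j$ satisfies $|h_j|\le Ce^{-\psi-\delta z}$. We claim that $|\ph_j|\le Ce^{-\psi}$ on some interval $[R_0,\infty)$, uniformly in $j$.

Take $R_0$ large. For each $j$ there is $z_j\in[R_0,\infty]$ such that $p_j\ge\psi'^2$ on $(R_0,z_j)$ and $p_j\le\psi'^2$ on $(z_j,\infty)$. It is finite exactly if $|N_j|\le N$. For $z\ge z_j$, let $G_j(z,\cdot)$ solve the homogeneous equation with value $0$ and derivative $1$ at $z$. By comparison, $0\le G_j(z,s)\le(s-z)e^{\psi(s)-\psi(z)}$ for $s\ge z$. So $\int_z^\infty G_j(z,s)h_j(s)\,ds$ is a particular solution, bounded by $Ce^{-\psi}$.

It differs from $\ph_j$ by a homogeneous solution of size $O(e^{-aNz^2/2})$. If $|N_j|<N$, there is no such solution except $0$. If $|N_j|=N$, its Wronskian with $U_j$ vanishes by our assumption, and again it is $0$. This proves the claim for $z\ge z_j$. On $(R_0,z_j)$ it follows from the maximum principle, since $(\del_z^2-p_j)e^{-\psi}\le-aNe^{-\psi}$ there.

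By the derivative bounds, $O(z^C)$ modes account for half of $H$. Thus $H\le z^Ce^{-2\psi}$, which contradicts \eqref{size}. This proves (b).
\end{proof}

\section{The proof of Theorem \ref{main} and Corollary \ref{cor}}\label{sec6}

We use three known results.

First, $\omega=i\del\bar\del\cK$ for a smooth function $\cK$ on $X$, and for a suitable norm $\nu$ with translation invariant curvature on $E$,
\[
\cK=6\hat z^3/\tau_2+O(e^{-\delta\hat z}),\qquad\text{where }\nu=e^{-a\hat z^2/2}.
\]
See \cite{TY,He} and \cite[Section 3]{HSVZ1}. By Stokes' theorem, this norm is balanced.

Second, for each $\lambda\in\Lambda\setminus\{0\}$, the manifold $X$ with the complex structure defined by $\Omega_{\zeta_\lambda}$ is the complement of an $I_9$ fiber in a rational elliptic surface with section \cite[Theorems 1.3 and 1.6]{CJL}. There is only one such surface, namely $\mathsf y^2+W\mathsf{xy}+\mathsf y=\mathsf x^3$ over the $W$-line.

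Third, let $\log Q:=\log W^{-3}+\sum_{j\ge1}\frac{(3j)!}{j\,j!^3}W^{-3j}$. Up to a constant, $\frac{d\log Q}{dW}$ is the period of the standard differential over the cycle that vanishes at $W=\infty$. By the mirror theorem for local $\IP^2$ \cite{LLY}, the period ratio $\tau_W$ of the fiber is given for small $Q$ by the convergent series
\begin{equation}\label{mirror}
2\pi i\tau_W=3\log Q-9\sum_{j\ge1}j^2\GW_j(-Q)^j .
\end{equation}

Identify $M$ with the end of $X$ by Proposition \ref{solve}. By Theorem \ref{germ}, $\|w\|$ is balanced, so $\hat z=z+O(e^{-\delta z})$. Hence $\ph:=\cK'-\cK=O(e^{-\delta z})$, and
\begin{equation}\label{diff}
\Omega_\zeta=\Omega'_\zeta+2\zeta\,d\del\ph .
\end{equation}
Since $(\omega+\omega')\wedge i\del\bar\del\ph=\omega'^2-\omega^2=0$, the function $\ph$ is harmonic for the K\"ahler form $\frac12(\omega+\omega')$. Theorem \ref{main} therefore follows once we exclude both cases of Proposition \ref{lead}.

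\subsection{The exponential case}
Assume (a). We first note that $Y$ is even. Let $\iota$ be the involution of $\IP^2$ that induces $v\mapsto-v$ on $E$. It preserves $\cK$, by the maximum principle applied to $\iota^*\cK-\cK$. Up to Gaussian terms it acts by $(\xi,z,\theta)\mapsto(-\xi,z,\theta+\text{const})$, and it preserves $\cK'$, by Proposition \ref{solve}(2). So $Y$ is even, and its Fourier coefficients are real.

The family $\Omega_\zeta^{\rm GH}$ does not depend on the basis of $\Lambda$, up to scaling and rotation of $\zeta$. This is clear for the Calabi model. It holds for $P[v_0]$ because $\tau_2/|\lambda|^2$ is scale invariant, and because the sign $(-1)^{m+n}$ in $e_\lambda$ amounts to replacing $\xi$ by $\xi-v_*$. After a change of basis we may thus assume that $e^{-mz}Y$ contains a term $b\,e(nZ/\tau_2)$, with $n\ge1$ and $b\in\IR\setminus\{0\}$.

Now take $\zeta=i$, and work on the cover on which $y\in\IR$. Let $\theta'=\theta+O(e^{-\delta z})$ be the constant term of $u_0+P[v_0]$ at $t=0$. By \eqref{diff} and Proposition \ref{solve}(2),
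\[
\Omega_i=2i\,d\beta,\qquad\beta=Z\,d\theta'-Z_D(Z)\,dx+\del\ph+\text{Gaussian}.
\]
Fix $Z_0$ with large imaginary part $z$, and let $\varpi:=d\theta'-Z_D'(Z_0)dx$. We look for a torus $\mathbb T=\{Z=Z_0+s(x,\theta)\}$ on which $\Omega_i$ vanishes. The linear part of this equation is $s\mapsto ds\wedge\varpi$, a $\bar\del$-operator whose inverse on exact forms has norm $O(z^C)$. As $d\beta$ is exact, the contraction principle gives a solution $s=O(z^Ce^{-mz})$. The torus $\mathbb T$ is a compact holomorphic curve, and hence a fiber of $W$.

Let $\tilde Z$ and $-\tilde Z_D$ be the periods of $\beta$ over the $\theta$-circle and the $x$-circle of $\mathbb T$. They are locally holomorphic in $W$, and $\tau_W=-d\tilde Z_D/d\tilde Z$. On $\mathbb T$ we have $\beta=Z_0\,d\theta'-Z_D(Z_0)dx+s\varpi+\del\ph+O(z^Ce^{-2mz})$. Computing $\int_{\mathbb T}\beta\wedge\varpi$ from this, and also from the periods, yields
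\[
Z_D(\tilde Z)-\tilde Z_D=\int_{\mathbb T}\del\ph\wedge\varpi+O(z^Ce^{-2mz}).
\]
In the model, for $\ph$ independent of $\theta$, the integrand is $(\del_\xi\ph-\frac12\del_z\ph)\,dx\wedge d\theta$. The terms of $e^{-mz}Y$ that depend on $x$ integrate to zero, and $\overline{e(nZ/\tau_2)}$ is annihilated. Hence
\begin{equation}\label{action}
Z_D(\tilde Z)-\tilde Z_D=mb\,e(n\tilde Z/\tau_2)+O(e^{-(m+\delta)z}).
\end{equation}

On the other hand, $d\tilde Z$ is an entire function of $W$ times $d\log Q$. Since $e(\tilde Z/\tau_2)\to0$ as $W\to\infty$, this function is constant. We have $\tau_W=9\tilde Z/\tau_2+o(1)$, so \eqref{mirror} gives $Q=\varsigma\,e(3\tilde Z/\tau_2)$ with $\varsigma^3=1$. Integrating \eqref{mirror} and comparing with \eqref{ZD}, we obtain
\[
Z_D(\tilde Z)-\tilde Z_D=\frac{3\tau_2}{4\pi^2}\sum_{j\ge1}(-1)^j(\varsigma^j-1)\,j\,\GW_j\,e(3j\tilde Z/\tau_2).
\]
This is zero if $\varsigma=1$, and otherwise its leading coefficient is not real. Both contradict \eqref{action}.

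\subsection{The Gaussian case}
We first construct holomorphic functions for the Tian--Yau structure. Let $\tilde X$ be the triple cover of $X$, an affine cubic surface. Let $\Psi_i^0:=\sum_{n\equiv i}\Xi_n(v_0,u_0;\tau(t))$, so that $|\Psi^0|\asymp e^{a\rho z^2/6}$. Write $F:=F_{\tau(t)}$, and let $c'(\zeta)$ be the constant $F(\Phi)$ of Theorem \ref{germ}.

\begin{lem}\label{fibers}
For small $|\zeta|$ there is an $\Omega_\zeta$-holomorphic map $\Psi=\Psi^0+O(e^{a\rho z^2/6-\delta z})$ from $\tilde X$ to $\IC^3$, with the error uniform in $\zeta$. It is an isomorphism onto a surface $F=c(\zeta)$, and $|c(\zeta)|=|c'(\zeta)|$. It takes $\Omega_\zeta$ to $1+\zeta^2$ times the form $\Omega$ of the cubic $F=0$.
\end{lem}

\begin{proof}
We use $L^2$-estimates, as in \cite[Section 2]{HSVZ2}. For small $\delta'>0$, choose a strictly plurisubharmonic function $\psi=\frac13az^2-\delta'z+O(e^{-\delta z})$ on $X$. For instance, take a convex function of $-\log\nu$, where $\nu$ has positive curvature. By \eqref{norm}, $\frac13az^2-\delta'z$ is a strictly convex increasing function of $-\log\|e(u_0)\|$ for large $z$. So its Levi form for $\Omega^0_\zeta$ is at least $z^{-C}$, uniformly for small $\zeta$. The same then holds for $\psi$ and $\Omega_\zeta$. On a compact set, positivity holds by continuity.

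Cut off $\Psi^0$ and apply H\"ormander's theorem with the weight $e^{-\rho\psi}$. Together with interior estimates this gives $\Psi$. By averaging, we may assume that the deck group multiplies $\Psi$ by cube roots of unity.

The map $\Psi$ is proper, and the closure of its image meets the plane at infinity in the cubic $F=0$. By the theorems of Remmert--Stein and Chow, the image is algebraic, of degree at least $3$. The composition of $\Psi$ with a general projection to $\IC^2$ has degree $3$, as it does for $\Psi^0$. So the image is a cubic surface and $\Psi$ is generically injective. The deck symmetry forces the equation to be $F=c$. This surface is normal, and $\Psi$ is finite because $\psi$ is strictly plurisubharmonic. Hence $\Psi$ is an isomorphism and $c\ne0$. The ratio of the two $2$-forms is holomorphic and tends to $1$, so it equals $1$.

The balanced norm for $F=0$ has the form $|F(\cdot)|/\|\cdot\|^3$, for a homogeneous function $\|\cdot\|$ on $\IC^3$. By Theorem \ref{germ}, its value at $\Phi(v_0,u_0)$ is asymptotic to $e^{-a\rho z^2/2}$. So its value at $\Psi$ is asymptotic to $|c/c'|e^{-a\rho z^2/2}$. But $\Omega_\zeta\wedge\overline{\Omega_\zeta}=(1+|\zeta|^2)^2\,\Omega\wedge\overline\Omega$, whose integral over the part of $X$ bounded by $\Sigma_R$ is a constant multiple of $R^2$ up to $o(1)$. Hence $|c/c'|=1$.
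\end{proof}

By a \emph{family of rank $N$} we mean a function $b_\zeta=e(-Nu_0)g(v_0,\zeta)$ on $M$, with $g$ holomorphic for small $\zeta$. Then $g(\cdot,0)$ lies in the space of theta functions of order $9N$, which we identify with the forms of degree $3N$ modulo $F_\tau$.

\begin{lem}\label{flux}
\textup{(1)} For every family, $\int_{\Sigma_R}b_\zeta\,\Omega_\zeta^0\wedge\del\ph=-\zeta\,\mathfrak F_R(b_\zeta)$, with $\del$ taken in the model.

\textup{(2)} If the functions $g(\cdot,0)$ of some families of rank $N$ span the theta functions of order $9N$, then the Taylor coefficients in $\zeta$ of these families span $\mathcal H_N$.
\end{lem}

\begin{proof}
(1) The $(1,2)$-part of $db\wedge\Omega_\zeta^0=0$ reads $\zeta\,\overline{\Omega^0}\wedge\del b=2i\omega^0\wedge\bar\del b$. Integrating by parts, the left side of (1) becomes
\[
-2i\zeta\int_{\Sigma_R}\omega^0\wedge(b\,\del\ph+\ph\,\bar\del b)
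=-i\zeta\int_{\Sigma_R}\omega^0\wedge\left(b(\del-\bar\del)\ph-\ph(\del-\bar\del)b\right)=-\zeta\,\mathfrak F_R(b).
\]

(2) By \eqref{v0}, the $n$-th Taylor coefficient is $e^{aNz^2/2}$ times a polynomial in $z$ of degree at most $n$. It is harmonic, so it lies in $\mathcal H_N$ and only involves levels up to $n$. Its coefficient of $z^n$ is the coefficient of $s^n$ in
\[
e(-N\theta)\,e^{-aNy^2/2}\,e^{-aN(s^2+2sy)}\,g(\xi+2is,0).
\]
On each Fourier mode of $g$, this is the generating function of the Hermite functions. So these coefficients span level $n$, and the claim follows by induction.
\end{proof}

Now assume (b). Let $0<|\zeta|\le1/R$, so that $\rho R^2=R^2+O(1)$. Let $h$ and $h'$ be homogeneous polynomials in three variables whose degrees add up to $3N$. Evaluate $h$ at $\Psi$, and $h'$ at $\Phi\circ\pi_\zeta$. Near $\Sigma_R$ we have $dh\wedge\Omega_\zeta=0$ and $dh'\wedge\Omega'_\zeta=0$. By Stokes' theorem, this gives the exact identity
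\[
\int_{\Sigma_R}h\,dh'\wedge(\Omega_\zeta-\Omega'_\zeta)=0 .
\]
It plays the role of Alessandrini's identity in inverse problems \cite{Al}. By \eqref{diff} it says that $\int_{\Sigma_R}dh\wedge dh'\wedge\del\ph=0$.

The growth of $dh\wedge dh'$ matches the decay of $\ph$, up to powers of $R$. So replacing $\Psi$, $\Phi\circ\pi_\zeta$, and $\del$ by their models costs $O(e^{-\delta R})$. In the model, $dh\wedge dh'=b_\zeta\Omega^0_\zeta$ for a family of rank $N$. Lemma \ref{flux}(1) gives $\zeta\,\mathfrak F_R(b_\zeta)=O(e^{-\delta R})$. By Cauchy's estimates, the flux of each Taylor coefficient of $b_\zeta$ tends to $0$.

Up to a constant, $b_0$ is the form $\nabla F_\tau\cdot(\nabla h\times\nabla h')$. The fields $\nabla h\times\nabla h'$ span the divergence free vector fields of their degree. Any homogeneous field differs from a divergence free one by a multiple of the Euler field. So the $b_0$ span the part of degree $3N$ of the Jacobian ideal of $F_\tau$, modulo $F_\tau$. This part contains all forms if $N\ge2$, and then Lemma \ref{flux}(2) contradicts (b).

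If $N=1$, it has codimension one. Let $G$ be a cubic form outside it, and set $f:=G(\Psi)$, $f':=G(\Phi\circ\pi_\zeta)$, and $b_\zeta:=G(\Psi^0)$. We compute
\[
\Pi:=\int_{\Sigma_R}(f\,\Omega_\zeta-f'\,\Omega'_\zeta)\wedge dv_0
\]
in two ways. We have $f=c\,G/F$ and $f'=c'G/F$ under the two identifications with the complement of the cubic $F=0$. Hence $\Pi=(c-c')(1+\zeta^2)p(\zeta)$, where $p$ is the integral of $(G/F)\,\Omega\wedge[dv]$ over the boundary of a tube around that cubic. The function $p$ is holomorphic. Moreover $p(0)\ne0$, because by Griffiths' description of the Hodge filtration the residue of $(G/F)\Omega$ is not a multiple of $dv$.

On the other hand,
\[
\Pi=\int_{\Sigma_R}(f-f')\,\Omega'_\zeta\wedge dv_0+2\zeta\int_{\Sigma_R}f\,d\del\ph\wedge dv_0 .
\]
The form $\Omega'_\zeta\wedge dv_0=\Omega'_\zeta\wedge d(v_0-v)$ is Gaussian, and $f-f'=O(e^{aR^2/2-\delta R})$. So the first integral is $O(e^{-\delta R})$. In the second we integrate by parts and use $db_\zeta\wedge dv_0=2\pi i\,b_\zeta\Omega_\zeta^0/(1+\zeta^2)$. Lemma \ref{flux}(1) then gives
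\[
\frac c{c'}=1+\zeta^2k(\zeta)\,\mathfrak F_R(b_\zeta)+O(e^{-\delta R}),
\]
where $k$ is holomorphic, independent of $R$, and $k(0)\ne0$.

The left side has modulus $1$, by Lemma \ref{fibers}. Parseval's identity on the circle $|\zeta|=1/R$ now shows that each Taylor coefficient of $\mathfrak F_R(b_\zeta)$ tends to $0$. This supplies the missing family, and Lemma \ref{flux}(2) again contradicts (b).

Thus $\ph$ vanishes near infinity, and $\omega'=\omega$ there. This proves Theorem \ref{main}.\qed

\subsection{Proof of Corollary \ref{cor}}
The moduli $\tau$ and $\frac{a\tau+b}{c\tau+d}$ give the same pair $(\IP^2,E)$, with forms $\Omega$ that differ by the factor $c\tau+d$. The Tian--Yau metrics thus differ by the factor $|c\tau+d|$, and Theorem \ref{main} gives (1).

For (2), the coefficients of $\Omega_\zeta-\Omega^{\rm GH}_\zeta$ are Gaussian. The family $\Omega_\zeta^{\rm GH}$ is hyperk\"ahler, by the proof of Proposition \ref{solve}(1) with all $X_{N,d}$ omitted. It is invariant under $\del_\theta$, with moment map $\xi+2i\zeta z+\zeta^2\bar\xi$. So it is a Gibbons--Hawking structure with potential $\del_z\im(u_0+P[v_0])|_{\zeta=0}$, which is the stated series.\qed

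\section{Two examples}\label{sec7}

The following computations illustrate the conventions and are not used in the proofs.

First consider $\Phi_2^\sigma$. Let $X_0:=wq^{-1/8}$ be the monomial of $\mathcal O_{\IP^2}$. For $-\frac12<\sigma<0$, the stable extensions of $\mathcal O_S^{\oplus k}$ by $\mathcal O_D(4H)$ correspond to $k$-dimensional subspaces of $H^0(\mathcal O_L(1))$. They contribute $\Xi_2(1+X_0)^2$. For $0<\sigma<1$ only $k=0$ remains. This agrees with Lemma \ref{wall}, since $J_{(N,0,0)}=(-1)^{N-1}/N^2$. For $k=2$ we have $F^-=\Omega^1_{\IP^2}(1)$, so the term $\Xi_2X_0^2$ appears when $\sigma$ increases past $-\frac12$. Lemma \ref{wall} produces it from $\Xi_{-1}$, with coefficient equal to the leading coefficient $1$ of $f_{2,-1}$.

The second example tests the relative normalization of the two instanton series in \eqref{TBA}. At $t=0$, the exponent of the leading term of $X_{1,0}$ has a pole with coefficient proportional to $Z_D/\tau_2-\frac18$. This period should vanish at the nodal fiber $W^3=27$, where $3Z/\tau_2\approx0.462758\,i$. Truncating \eqref{ZD} after $j$ terms gives the following values. Convergence is slow because this point lies on the circle of convergence.

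\begin{center}
\begin{tabular}{c|cccccc}
$j$&$0$&$1$&$2$&$3$&$4$&$5$\\\hline
$Z_D/\tau_2-\frac18$&$-0.0179$&$-0.0055$&$-0.0029$&$-0.0019$&$-0.0014$&$-0.0011$
\end{tabular}
\end{center}

\end{document}
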